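\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\Bbbk}
\newcommand{\F}{\mathcal{F}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\wQ}{\widetilde{Q}}
\newcommand{\hZ}{\widehat{Z}}
\newcommand{\hsum}{\mathop{\widehat{\bigoplus}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Linearity of Novikov and cohomology jump loci]
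{Linearity of Novikov and cohomology jump loci of quasi-K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Bieri--Neumann--Strebel--Renz invariants of a
quasi-compact K\"ahler manifold are, in every degree, complements of
finite unions of rational linear subspaces. We also prove that the
cohomology jump loci of any constructible complex on such a manifold are
finite unions of translated subtori, over a field of arbitrary
characteristic. Both results come from a localization formula, which
expresses Novikov homology in terms of vanishing cycles along the zeros of
a logarithmic one-form. This gives restrictions on the homotopy types of
smooth varieties which no finite-dimensional local system detects.
\end{abstract}

\maketitle

\section{Introduction}

The cohomology jump loci of a smooth complex variety are unions of
translated subtori. Dimca, Papadima and Suciu \cite{DPS} showed how much
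this fact says about Serre's problem on fundamental groups of varieties.
It has two limitations: the coefficients must have characteristic zero, and
the loci only see abelian covers. In this paper we remove both, in all
degrees.

Throughout, $M=X\setminus D$ is a \emph{quasi-K\"ahler manifold}: $X$ is a
connected compact K\"ahler manifold, and $D$ is a simple normal crossing
divisor, possibly empty. We set $G=\pi_1(M)$.

\subsection{Characteristic varieties}
Let $\K$ be an algebraically closed field. A bounded complex $\F$ of
sheaves of $\K$-vector spaces on $M$ is \emph{constructible} if there are
closed analytic sets $X=X_0\supsetneq X_1\supset\dots\supset X_r=\emptyset$
such that the cohomology sheaves of $\F$ are locally constant, of finite
rank, on each $M\cap(X_l\setminus X_{l+1})$. Its \emph{characteristic
varieties} are the Zariski closed sets
\[
\V^i_j(M,\F)=\{\rho\in\Hom(G,\K^*)\mid \dim H^i(M,\F\otimes\K_\rho)\ge j\},
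\qquad j\ge 1.
\]
A rational subspace $U\subseteq H^1(M,\R)$ determines a subtorus
$T_U\subseteq\Hom(G,\K^*)$, with cocharacter lattice $U\cap H^1(M,\Z)$.
We call $U$ a \emph{Hodge subspace} if it is a mixed Hodge substructure;
see \S\ref{ss:forms}. In \S\ref{ss:zeros} we attach to $(X,D)$ a
\emph{finite} set $\U$ of Hodge subspaces.

\begin{thm}\label{thm:A}
Let $\K$ be an algebraically closed field of any characteristic, and let
$\F$ be a constructible complex on $M$.
\begin{enumerate}
\item Every irreducible component of $\V^i_j(M,\F)$ is a translate of a
subtorus $T_U$, where $U$ is a Hodge subspace.
\item If $\F$ is a local system, then $U\in\U$.
\item If $\operatorname{char}\K>0$ and $\F=\K$, then each component
contains a character of finite order.
\end{enumerate}
\end{thm}

For constant complex coefficients, the structure of these loci was found by
Green--Lazarsfeld \cite{GL}, Simpson \cite{Si1}, Arapura \cite{Ar}, Wang
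\cite{Wa} and Budur--Wang \cite{BW1,BW2}. For constructible complexes, see
Schnell \cite{Sc}, Bhatt--Schnell--Scholze \cite{BSS}, Budur--Wang
\cite{BW3} and Esnault--Kerz \cite{EK}. These linearity theorems all use
coefficients of characteristic zero. In positive characteristic, the case
of degree one, with $M$ compact and $\F=\K$, is due to Delzant \cite{De1}.
As far as we know, Theorem \ref{thm:A} is new in positive characteristic
even for the higher cohomology of projective manifolds, and for perverse
sheaves on abelian varieties.

\subsection{The $\Sigma$-invariants}
Now let $\K$ be $\Z$ or a field. For $a\in H^1(M,\R)=\Hom(G,\R)$, the
\emph{Novikov ring} $\Lambda_a$ consists of the formal sums
$\sum_{g\in G} r_g\,g$, with $r_g\in\K$, such that for each $T\in\R$ only
finitely many $g$ with $a(g)\le T$ have $r_g\neq0$. Set
\[
\Sigma^q(M,\K)=\{a\in H^1(M,\R)\mid H_i(M,\Lambda_a)=0
\text{ for all } i\le q\}.
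\]
Up to a sign convention, $\Sigma^1(M,\Z)$ is the invariant of $G$ defined
by Bieri, Neumann and Strebel \cite{BNS}. If $M$ is aspherical, the sets
$\Sigma^q(M,\Z)$ are the Bieri--Renz invariants of $G$, which govern the
finiteness properties of the subgroups containing $[G,G]$; see
\cite{BR,Bi,FGS}. These sets are non-abelian analogues of the complements
of jump loci. For a general finite complex they need not be symmetric under
$a\mapsto -a$, nor rationally defined.

\begin{thm}\label{thm:B}
For every $q\ge0$ there are subspaces $U_1,\dots,U_m\in\U$ such that
\[
\Sigma^q(M,\K)=H^1(M,\R)\setminus(U_1\cup\dots\cup U_m).
\]
\end{thm}

For $q=1$ this was proved by Delzant \cite{De2} in the compact case, using
Simpson's Lefschetz theorem \cite{Si2}, and by Rogov \cite{Ro} in the
quasi-projective case. In higher degrees, Papadima--Suciu \cite{PS} and
Suciu \cite{Su} bounded $\Sigma^q$ from above in terms of characteristic
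varieties, while Llosa Isenrich--Py \cite{LP} obtained points of $\Sigma^q$
from one-forms with finitely many zeros. We know of no earlier structure
theorem for $q\ge2$. Note that, in these degrees, Theorem \ref{thm:B}
concerns the space $M$; it concerns the group $G$ when $M$ is aspherical.

\subsection{Localization}
Call a logarithmic one-form \emph{good} if none of its residues is a
non-zero real number. Every class in $H^1(M,\R)$ is the real part of a good
form. Both theorems rest on the following formula, in which the zero locus
may have any dimension and any singularities.

\begin{thm}\label{thm:C}
Let $\omega$ be a good form, and $a=[\re\omega]$. Lift a small
neighborhood of the zero locus of $\omega$ to the universal cover, and let
$\sigma$ run through the components of the lift. Then
\[
H_i(M,\Lambda_a)\cong\hsum_\sigma\,\Phi_{i,\sigma}(\omega),
\]
a completed direct sum of groups of vanishing cycles. The group
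$\Phi_{i,\sigma}(\omega)$ depends only on the restriction of $\omega$ to
$\sigma$, and its isomorphism type does not change when $\omega$ is
multiplied by $e^{\ii\theta}$.
\end{thm}

The terms are defined in \S\ref{sec:loc}. The point is that the summands
do not interact, because for generic $\varepsilon$ no gradient line of
$\re(e^{-\ii\varepsilon}\omega)$ joins two zeros. This observation is
classical in Picard--Lefschetz theory, and Kontsevich and Soibelman
\cite{KoS} use it for exponential integrals of closed holomorphic
one-forms. The relevance of such connecting orbits to Novikov theory was
stressed by Farber \cite{Fa}. The idea of studying characteristic varieties
through valuations comes from \cite{BG,Ca,De1}.

Section \ref{sec:flows} constructs the flow, and Section \ref{sec:loc}
proves Theorem \ref{thm:C}. Theorems \ref{thm:A} and \ref{thm:B} are proved
in Sections \ref{sec:char} and \ref{sec:sigma}. Section \ref{sec:app}
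contains applications and examples.

\section{Logarithmic one-forms and their flows}\label{sec:flows}

In this section we attach a Hodge subspace to each logarithmic one-form,
and a flow without connecting orbits to each good form.

\subsection{Hodge subspaces}\label{ss:forms}
Let $\Omega=H^0(X,\Omega^1_X(\log D))$. We use the following facts from
Hodge theory \cite{Del}, valid for any compact K\"ahler $X$: the forms in
$\Omega$ are closed, and
\begin{equation}\label{eq:hodge}
H^1(M,\C)=\Omega\oplus\overline{H^0(X,\Omega^1_X)}.
\end{equation}
Let $D_i$ be the components of $D$, with meridians $\gamma_i$, and let
$c_i(\omega)$ be the residue of $\omega$ along $D_i$.

\begin{lemma}\label{lem:rep}
Each $a\in H^1(M,\R)$ equals $[\re\omega_a]$ for a unique
$\omega_a\in\Omega$ with purely imaginary residues. The map
$a\mapsto\omega_a$ is $\R$-linear.
\end{lemma}

\begin{proof}
By \eqref{eq:hodge}, there is $\eta\in\Omega$ with
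$2\pi\ii\,c_i(\eta)=a(\gamma_i)$ for all $i$. The class $a-[\re\eta]$ comes
from $X$, so it is the real part of a holomorphic form. If $a=0$, the
residues of $\omega_a$ vanish. Then $\omega_a$ is a holomorphic form on $X$
with exact real part, hence zero.
\end{proof}

A rational subspace $U\subseteq H^1(M,\R)$ is a \emph{Hodge subspace} if
$[\im\omega_a]\in U$ for all $a\in U$. This is equivalent to being a mixed
Hodge substructure, and it is the only form of the condition that we use.

\subsection{The real blow-up}
To allow constructible coefficients, fix a simple normal crossing divisor
$E\supseteq D$. For local systems we always take $E=D$.

Let $\pi\colon Q\to X$ be the real oriented blow-up along $D$. This is a
compact manifold with corners, obtained by passing to polar coordinates
normal to each $D_i$. The inclusion $\iota\colon M\to Q$ of its interior is
a homotopy equivalence. The \emph{strata} of $Q$ are the preimages of the
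strata of $X$ defined by $E$.

A \emph{log field} is a smooth section of $T_X(-\log E)$. In polar
coordinates, the equation $\dot z=uz$ reads $\dot r=r\re u$,
$\dot\theta=\im u$. Hence a log field defines a smooth vector field on $Q$,
with a complete flow $\varphi_t$ which preserves the strata.

\subsection{Zero loci}\label{ss:zeros}
For $\omega\in\Omega$, let $Z=Z(\omega)\subseteq X$ be its zero set as a
section of $\Omega^1_X(\log E)$, and let $\hZ=\pi^{-1}(Z)$. The set $Z$ is
disjoint from the polar divisor $P$, the union of those $D_i$ with
$c_i(\omega)\ne0$. Define the rational subspace
\[
U_\omega=\{b\in H^1(Q,\R)\mid b \text{ vanishes on some neighborhood of }\hZ\}.
\]

\begin{lemma}\label{lem:zero}
Near $Z$ we have $\omega=dh$, with $h$ holomorphic and $h|_Z=0$. In
particular, $[\omega]\in U_\omega\otimes\C$. Moreover, $U_\omega$ is a Hodge
subspace.
\end{lemma}

\begin{proof}
Suppose the local primitives of a closed holomorphic one-form are locally
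constant on $Z$. Then those which vanish on $Z$ glue to a primitive on a
neighborhood of $Z$. This applies to $\omega$. Indeed, a dense open subset
of each local irreducible component of $Z$ lies in one stratum, and at a
point of $Z$ the form $\omega$ annihilates the tangent space of the stratum.

Now let $b\in U_\omega$. If $D_i$ meets $Z$, then $\hZ$ contains a meridian
of $D_i$, so $b(\gamma_i)=0$. Thus $\omega_b$ is holomorphic near $Z$, and
there $\re\omega_b=du$, with $u$ pluriharmonic. By the maximum principle,
$u$ is locally constant on the compact analytic set $Z$. The local
primitives of $\omega_b$ therefore have locally constant real part on $Z$,
so they are locally constant on $Z$. Hence $\omega_b$ is exact near $Z$,
and $[\im\omega_b]\in U_\omega$.
\end{proof}

Let $\U$ be the set of subspaces $U\subseteq H^1(M,\R)$ such that
$U=U_{\omega_b}$ for all $b$ in a dense subset of $U$. It consists of Hodge
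subspaces, and it contains $\{0\}$.

\begin{lemma}\label{lem:finite}
The set $\U$ is finite.
\end{lemma}

\begin{proof}
Otherwise, there are distinct $U_n\in\U$ of the same dimension, converging
in the Grassmannian to a subspace $U_\infty$. Given $a\in U_\infty$, choose
$b_n\in U_n$ with $U_{\omega_{b_n}}=U_n$ and $b_n\to a$. The class $a$
vanishes on $\pi^{-1}(V)$, for some open $V\supseteq Z(\omega_a)$. For large
$n$ we have $Z(\omega_{b_n})\subseteq V$, and so $a\in U_n$. Applying this
to a basis of $U_\infty$ gives $U_n=U_\infty$ for all large $n$, a
contradiction.
\end{proof}

Given $\omega$, we fix an open neighborhood $O$ of $\hZ$ in $Q$ with the
following properties: its closure misses $\pi^{-1}(P)$, the function $h$ is
defined on it, and all classes in $U_\omega$ vanish on it.

\subsection{Flows without connecting orbits}

\begin{definition}
A \emph{Lyapunov pair} for $\omega$ consists of a log field $\xi$ vanishing
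on $\hZ$ and a smooth closed real one-form $\alpha$ on $Q$, such that:
\begin{enumerate}
\item[(L1)] $\alpha(\xi)>0$ on $Q\setminus\hZ$;
\item[(L2)] $\alpha=du$ on $O$, for a function $u$ vanishing on $\hZ$;
\item[(L3)] no non-constant orbit tends to $\hZ$ both as $t\to+\infty$ and
as $t\to-\infty$.
\end{enumerate}
\end{definition}

\begin{prop}\label{prop:flow}
Let $\omega$ be good, and $a=[\re\omega]$.
\begin{enumerate}
\item There is a Lyapunov pair $(\xi,\alpha)$ with $[\alpha]=a$ and
$u=\re h$.
\item Every $a'\in U_\omega$ close enough to $a$ equals $[\alpha']$, for a
Lyapunov pair $(\xi,\alpha')$ with the same field $\xi$.
\end{enumerate}
\end{prop}

\begin{proof}
Write $c_i=c_i(\omega)$, and let indices run over the components of $P$.
Let $\ell_i=\log|s_i|$, where $s_i$ is the canonical section of
$\mathcal O(D_i)$, measured with a Hermitian metric. At points of $D_i$,
the logarithmic vector $v_i=c_i^{-1}z_i\,\partial/\partial z_i$ is well
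defined. It satisfies $\omega(v_i)=1$, $d\ell_i(v_i)=\re(1/c_i)$, and
$d\ell_j(v_i)=0$ for $j\ne i$. For all weights $t_j\in[0,1]$, we get
\begin{equation}\label{eq:pos}
\Big(\re\omega-\sum_j t_j\re(c_j)\,d\ell_j\Big)(v_i)
=1-t_i\frac{(\re c_i)^2}{|c_i|^2}>0,
\end{equation}
because $\omega$ is good. By compactness, for small $\delta>0$ we can extend
$v_i$ to $\{|s_i|<2\delta\}$ so that $\omega(v_i)=1$, and so that the left
side of \eqref{eq:pos} stays positive for all weights. We may assume that
these sets miss $\pi(O)$.

Choose a smooth function $\chi$ on $\R$ with $0\le\chi'\le1$, with
$\chi'=1$ near $-\infty$, and with $\chi=0$ on $[\log\delta,\infty)$. Set
\[
\alpha=\re\omega-\sum_i\re(c_i)\,d(\chi\circ\ell_i).
\]
The radial poles cancel, so $\alpha$ is smooth on $Q$. It represents $a$,
and it equals $\re\omega$ outside the compact set
$N=\bigcup_i\{|s_i|\le\delta\}$.

Let $\omega^\sharp$ be the log field dual to $\omega$ for a Hermitian metric
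on $T_X(-\log E)$, so that $\omega(\omega^\sharp)=|\omega|^2$. Glue
$\omega^\sharp$ on $X\setminus N$ to the fields $v_i$ by a partition of
unity. The resulting field $\xi_0$ vanishes on $Z$, and off $Z$ both
$\omega(\xi_0)$ and $\alpha(\xi_0)$ are positive real numbers. For small
$\varepsilon$, the field $\xi=e^{\ii\varepsilon}\xi_0$ satisfies (L1): on
$N$ by compactness, and elsewhere because
$\alpha(\xi)=\cos\varepsilon\cdot\omega(\xi_0)$. Condition (L2) holds with
$u=\re h$.

It remains to arrange (L3). The form $\omega$ is smooth on
$Q^\circ=Q\setminus\pi^{-1}(P)$, and has the primitive $h$ on $O$. Thus it
has periods on the countable group $H_1(Q^\circ,O;\Z)$, obtained by
integrating and subtracting the boundary values of $h$. Choose
$\varepsilon$ so that no period lies on the ray $e^{\ii\varepsilon}\R_{>0}$.
An orbit violating (L3) would lie in $Q^\circ$, since $\pi^{-1}(P)$ is
closed and invariant. As $h$ tends to $0$ at both ends, the integral of
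$\omega$ along this orbit would be a period. But this integral is
$e^{\ii\varepsilon}\int\omega(\xi_0)\,dt$, which lies on the ray. This
proves (1).

For (2), represent a basis of $U_\omega$ by closed forms $\beta_l$ which, on
$O$, are differentials of functions vanishing near $\hZ$. By compactness,
$\alpha'=\alpha+\sum t_l\beta_l$ satisfies (L1) when the $t_l$ are small.
The other two conditions are clear.
\end{proof}

\section{Localization of Novikov homology}\label{sec:loc}

In this section we prove Theorem \ref{thm:C}, for constructible
coefficients. Here $\K$ is $\Z$ or a field, and $\F$ is a bounded complex
of sheaves of $\K$-modules on $Q$. We assume that its cohomology sheaves
are locally constant on the strata, with finitely generated stalks. Sheaves,
forms and flows keep their names when lifted to the universal cover $\wQ$.
For the sheaf theory, see \cite[Chapters II, III]{KaS}.

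\subsection{Novikov complexes}
Choose a bounded c-soft resolution $\I$ of $\F$ on $Q$, and set
\[
C(\F)=\Gamma_c(\wQ,\I),\qquad
N_a(\F)=\Lambda_a\otimes^L_{\K G}C(\F).
\]
By the projection formula, $L\otimes^L_{\K G}C(\F)$ computes
$H^*(Q,\F\otimes L)$ for any local system $L$. If $n=\dim M$ and
$\F=\iota_!\K[2n]$, Poincar\'e duality identifies $C(\F)$ with the chain
complex of the universal cover of $M$. In that case,
\begin{equation}\label{eq:PD}
H^{-i}(N_a(\F))=H_i(M,\Lambda_a).
\end{equation}

Let $f\colon\wQ\to\R$ be continuous, with $f(gx)=f(x)+a(g)$. Put
\[
\widehat C=\varprojlim_{T\to\infty}\Gamma_c(\{f\le T\},\I).
\]
This consists of the sections over $\wQ$ whose support meets each
$\{f\le T\}$ in a compact set. It is a complex of $\Lambda_a$-modules, and
the transition maps of the limit are surjective.

\begin{lemma}\label{lem:compl}
The complex $C(\F)$ is quasi-isomorphic to a bounded complex of finitely
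generated free $\K G$-modules. The natural map $N_a(\F)\to\widehat C$ is a
quasi-isomorphism.
\end{lemma}

\begin{proof}
Triangulate $Q$ compatibly with the strata. Both assertions make sense for
all complexes constructible with respect to the triangulation. They are
stable under shifts and cones, since $C$ and $\widehat C$ are exact on
c-soft sheaves. So it is enough to treat the constant sheaf on a closed
simplex. The preimage of the simplex is a disjoint union of copies indexed
by $G$, and the two complexes reduce to $\K G$ and $\Lambda_a$.
\end{proof}

We will use the following fact several times. Suppose a locally closed set
$Y\subseteq\wQ$ is homeomorphic to $Y_0\times J$, where $J$ is a half-open
interval, and each $\{y\}\times J$ lies in an orbit of a log field. Then
\begin{equation}\label{eq:half}
H^*_c(Y,\F)=0.
\end{equation}
Indeed, the cohomology sheaves of $\F$ are constant along orbits, and
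$H^*_c(J)=0$. By base change, the direct image with proper supports on
$Y_0$ vanishes.

\subsection{Stable sets}
Let $(\xi,\alpha)$ be a Lyapunov pair for $\omega$, let $a=[\alpha]$, and
let $f$ be a primitive of $\alpha$ on $\wQ$. Let $\sigma$ run through the
components of the preimage of $O$ in $\wQ$. On each of them, $f-u$ is a
constant $c(\sigma)$, and $c(g\sigma)=c(\sigma)+a(g)$. Define
\[
W(\sigma)=\{x\in\wQ\mid \varphi_tx\in\sigma\text{ for large $t$, and its
image in $Q$ tends to }\hZ\}.
\]
These sets depend on $\xi$, but not on $\alpha$.

Along any orbit, the function $\alpha(\xi)$ is non-negative and Lipschitz
in $t$. If it is integrable on a half-line, then it tends to $0$, and the
orbit in $Q$ tends to $\hZ$. Consequently, the closed set
\[
S_T=\{x\in\wQ\mid f(\varphi_tx)\le T\text{ for all }t\}
\]
is the disjoint union of the sets $W(\sigma)$ with $c(\sigma)\le T$.

\begin{lemma}\label{lem:discrete}
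Each of these sets $W(\sigma)$ is open in $S_T$. Hence they form a locally
finite family of closed subsets of $\wQ$.
\end{lemma}

\begin{proof}
Suppose $x_n\in S_T\setminus W(\sigma)$ and $x_n\to x\in W(\sigma)$. Fix a
compact neighborhood $B\subset O$ of $\hZ$. Passing to a subsequence, we
find times $s_n\ge0$ such that $\varphi_{s_n}x_n\in\sigma$, and the images
of these points in $Q$ tend to $\hZ$.

The orbit of $x_n$ cannot stay over $B$ after time $s_n$, since then
$x_n\in W(\sigma)$. Let $t_n>s_n$ be the first time when its image reaches
$\partial B$, at a point $y_n$. Since $\hZ$ consists of rest points,
$t_n-s_n\to\infty$. We may assume that $y_n\to y\in\partial B$.

The integral of $\alpha(\xi)$ along the forward orbit of $x_n$ is at most
$T-f(x_n)$, which is bounded. As $t_n\to\infty$, it follows that
$\alpha(\xi)$ is integrable along the \emph{whole} orbit of $y$. This orbit
is non-constant and tends to $\hZ$ in both directions, contradicting (L3).
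\end{proof}

Given modules $L_\sigma$, write $\hsum_\sigma L_\sigma$ for the module of
families $(x_\sigma)$ such that, for each $T$, only finitely many
$x_\sigma$ with $c(\sigma)\le T$ are non-zero. This operation is exact. Its
result is zero if and only if every $L_\sigma$ is zero.

\begin{prop}\label{prop:loc}
Restriction of sections gives a $\Lambda_a$-linear quasi-isomorphism
\[
N_a(\F)\longrightarrow \widehat L:=\hsum_\sigma\Gamma_c(W(\sigma),\I).
\]
\end{prop}

\begin{proof}
The forward orbit of a point of $\{f\le T\}\setminus S_T$ crosses the level
$f=T$ exactly once, and transversely. So the flow identifies this set with
$(\{f=T\}\setminus S_T)\times(-\infty,0]$. By \eqref{eq:half} and Lemma
\ref{lem:discrete}, the restriction map
\[
\Gamma_c(\{f\le T\},\I)\longrightarrow\Gamma_c(S_T,\I)
=\bigoplus_{c(\sigma)\le T}\Gamma_c(W(\sigma),\I)
\]
is a quasi-isomorphism. Both towers have surjective transition maps, so the
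limit map $\widehat C\to\widehat L$ is a quasi-isomorphism. It is
$\Lambda_a$-linear, where $g\in G$ carries the summand $\sigma$ to the
summand $g\sigma$. Now apply Lemma \ref{lem:compl}.
\end{proof}

\subsection{Vanishing cycles}
We next describe the summands without reference to a flow. Fix $\sigma$.
For $V\subseteq O$, denote by $V_\sigma$ the preimage of $V$ in $\sigma$.
Define
\[
\Phi^i_\sigma(\omega,\F)=\varprojlim_V H^i_c(V_\sigma\cap\{\re h\le0\},\F).
\]
Here $V$ runs over the open neighborhoods of $\hZ$ in $O$, and the
transition maps are extensions by zero.

\begin{lemma}\label{lem:van}
\begin{enumerate}
\item If $(\xi,\alpha)$ is a Lyapunov pair with $u=\re h$, then
$H^i_c(W(\sigma),\F)\cong\Phi^i_\sigma(\omega,\F)$.
\item For every real $\theta$, we have
$\Phi^i_\sigma(e^{\ii\theta}\omega,\F)\cong\Phi^i_\sigma(\omega,\F)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\xi$ be a log field and $u$ a smooth function on $O$, both vanishing
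on $\hZ$, with $du(\xi)>0$ on $O\setminus\hZ$. Fix a compact neighborhood
$B\subset O$ of $\hZ$. A half-orbit which stays in $B$ tends to $\hZ$, so
$u$ tends to $0$ along it. Let $A$ be the closed set of points whose
forward orbit stays in $B$; note that $u\le0$ on $A$. We claim that
\begin{equation}\label{eq:lim}
\varprojlim_V H^i_c(V_\sigma\cap\{u\le0\},\F)\cong
\varprojlim_V H^i_c(V_\sigma\cap A_\sigma,\F).
\end{equation}

To prove this, we use neighborhoods as in Gromoll--Meyer \cite{GM}. Take
any compact neighborhood $B'\subseteq B$ of $\hZ$, and an open neighborhood
$V_0$ of $\hZ$ whose closure lies in the interior of $B'$. There is
$\eta>0$ such that $u$ varies by more than $2\eta$ along any orbit segment
in $B'$ joining $V_0$ to $\partial B'$. Let $V$ be the union of the orbit
segments in $B'\cap\{|u|<\eta\}$ which meet $V_0$. No such segment reaches
$\partial B'$. Hence $V$ is open, and an orbit through a point of $V$ stays
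in $V$ as long as $|u|<\eta$. These sets $V$ form a neighborhood basis of
$\hZ$.

Let $x\in(V\cap\{u\le0\})\setminus A$. The forward orbit of $x$ leaves $B$,
so it reaches $u=\eta$. Its backward orbit reaches $u=-\eta$, since
otherwise $u$ would decrease from a value $\le0$ to the limit $0$. Thus
$(V_\sigma\cap\{u\le0\})\setminus A_\sigma$ is a product as in
\eqref{eq:half}, with $J=(-\eta,0]$. So the restriction map is an
isomorphism for every $V$ in the basis, and \eqref{eq:lim} follows.

(1) In this case, for $V$ as above,
\[
V_\sigma\cap A_\sigma=W(\sigma)\cap\{f>c(\sigma)-\eta\}.
\]
The inclusion $\subseteq$ is clear. Conversely, the forward orbit of a
point on the right eventually lies over $V_0$, inside $\sigma$. Followed
backwards to its starting point, it cannot reach $\partial B'$, by the
choice of $\eta$. This gives the other inclusion. The complement of this
open set in $W(\sigma)$ is a product as in \eqref{eq:half}, with
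$J=(-\infty,0]$. Hence the right side of \eqref{eq:lim} is
$H^i_c(W(\sigma),\F)$.

(2) Take $\xi=\omega^\sharp$. If $|\theta|<\pi/2$, then \eqref{eq:lim}
applies to $u=\re(e^{\ii\theta}h)$, and its right side does not depend on
$\theta$. For general $\theta$, repeat this step.
\end{proof}

\subsection{Proof of Theorem \ref{thm:C}}
Take $E=D$ and $\F=\iota_!\K[2n]$, and set
$\Phi_{i,\sigma}(\omega)=\Phi^{-i}_\sigma(\omega,\F)$. Apply Proposition
\ref{prop:loc} to the pair from Proposition \ref{prop:flow}(1). The theorem
follows from \eqref{eq:PD} and Lemma \ref{lem:van}. \qed

\section{Characteristic varieties in any characteristic}\label{sec:char}

In this section $\K$ is an algebraically closed field. Until
\S\ref{ss:modif}, $\F$ is a complex on $Q$ as in \S\ref{sec:loc}. For a
field $K\supseteq\K$ and a character $\rho\colon G\to K^*$, let $K_\rho$ be
the corresponding right $\K G$-module, and write
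$b^i(\rho)=\dim_K H^i(Q,\F\otimes K_\rho)$. By Lemma \ref{lem:compl}, the
function $b^i$ is upper semicontinuous on the character variety.

\subsection{Twisting a non-archimedean character}

\begin{prop}\label{prop:twist}
Let $K$ be complete for a real valuation $v$ which is trivial on $\K$. Let
$\rho\colon G\to K^*$ be a character, and set $a=v\circ\rho$ and
$U=U_{\omega_a}$. Then $b^i(\rho\tau)=b^i(\rho)$ for all $\tau\in T_U$ and
all $i$.
\end{prop}

\begin{proof}
The form $\omega_a$ is good, so Propositions \ref{prop:flow} and
\ref{prop:loc} apply to it. Both $\rho$ and $\rho\tau$ extend to ring
homomorphisms $\Lambda_a\to K$, since the series converge. Hence
$b^i(\rho)$ is the dimension of the $i$-th cohomology of
$K_\rho\otimes^L_{\Lambda_a}\widehat L$, and likewise for $\rho\tau$.

The classes in $U$ vanish on $O$. So $\tau$ is trivial on the stabilizer in
$G$ of each $\sigma$. Choose one $\sigma_0$ in each $G$-orbit, and let
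$\Psi$ act on the summand $g\sigma_0$ of $\widehat L$ as multiplication by
$\tau(g)$. This is a well-defined automorphism of the complex $\widehat L$.
It satisfies $\Psi(\lambda x)=\tau_*(\lambda)\Psi(x)$, where $\tau_*$ is the
automorphism of $\Lambda_a$ given by $g\mapsto\tau(g)g$. Since
$\rho\tau=\rho\circ\tau_*$, the pair $(\tau_*,\Psi)$ induces an isomorphism
\[
K_{\rho\tau}\otimes^L_{\Lambda_a}\widehat L\cong
K_{\rho}\otimes^L_{\Lambda_a}\widehat L. \qedhere
\]
\end{proof}

\begin{corollary}\label{cor:coset}
Every irreducible component $Y$ of $\{b^i\ge j\}\subseteq\Hom(G,\K^*)$ is a
translate of $T_U$, for some $U\in\U$.
\end{corollary}

\begin{proof}
We may assume $d=\dim Y>0$. Let $\rho\colon G\to\K(Y)^*$ be the generic
point of $Y$. Choose $g_1,\dots,g_d\in G$ such that the $\rho(g_l)$ form a
transcendence basis of $\K(Y)$. Let $\lambda_1,\dots,\lambda_d$ be real
numbers, linearly independent over $\Q$. The monomial valuation with
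$v(\rho(g_l))=\lambda_l$ extends to $\K(Y)$. Let $K$ be the completion, and
define $a$ and $U$ as in Proposition \ref{prop:twist}.

The map $U\to\R^d$, $b\mapsto(b(g_l))_l$, is rational, and its image
contains $(\lambda_l)_l$. So it is surjective, and $\dim U\ge d$. For
$\tau\in T_U$, the character $\rho\tau$ is the generic point of $\tau Y$. By
Proposition \ref{prop:twist}, the irreducible set $T_U\cdot Y$ lies in
$\{b^i\ge j\}$. It therefore equals $Y$. Comparing dimensions, we see that
$Y$ is a single coset of $T_U$, and $\dim U=d$.

In particular, $U$ does not depend on the $\lambda_l$, and the map
$U\to\R^d$ is an isomorphism. As the $\lambda_l$ vary, $a$ runs through a
dense subset of $U$. Thus $U\in\U$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:A}}\label{ss:modif}
If $\F$ is a local system on $M$, apply Corollary \ref{cor:coset} to
$R\iota_*\F$, with $E=D$. This proves Part (2). For Part (3), note that the
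loci are defined over $\mathbb F_p$. So each component has a point over
$\overline{\mathbb F}_p$, and such a character has finite order.

For Part (1), we use Hironaka's principalization theorem. It gives a
composition $\mu\colon X'\to X$ of blow-ups with smooth centers, such that
$E=\mu^{-1}(D\cup X_1)$ is a simple normal crossing divisor, and such that
$\mu^{-1}(D)$ and all $\mu^{-1}(X_l)$, $l\ge1$, are unions of components of
$E$. The manifold $M'=\mu^{-1}(M)$ is quasi-K\"ahler. It has the same
fundamental group and the same Hodge subspaces as $M$. The complex
$\mu^*\F$ is locally constant on the strata, so Corollary \ref{cor:coset}
applies to $R\iota_*\mu^*\F$.

Since $\mu\colon M'\to M$ is a proper map of degree one between oriented
manifolds, the trace map splits $\K\to R\mu_*\K$. Hence
$R\mu_*\mu^*\F\cong\F\oplus\mathcal G$ for some $\mathcal G$. Accordingly,
$\dim H^i(M',\mu^*\F\otimes\K_\rho)$ is the sum of two upper semicontinuous
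functions of $\rho$, coming from $\F$ and from $\mathcal G$.

Let $Y$ be a component of $\V^i_j(M,\F)$, and let $j_1\ge j$ and $j_2$ be
the generic values of the two functions on $Y$. Near the generic point of
$Y$, they are at most $j_1$ and $j_2$. So, in that neighborhood,
$\V^i_{j_1+j_2}(M',\mu^*\F)$ is contained in $\V^i_j(M,\F)$. It follows that
$Y$ is a component of $\V^i_{j_1+j_2}(M',\mu^*\F)$, and we are done. \qed

\section{The $\Sigma$-invariants}\label{sec:sigma}

In this section $\K$ is $\Z$ or a field, and $E=D$. Set
\[
I(a)=\{i\mid H_i(M,\Lambda_a)\ne0\},\qquad
\mathcal N=H^1(M,\R)\setminus\Sigma^q(M,\K).
\]
Thus $a\in\mathcal N$ exactly when $I(a)$ meets $[0,q]$.

\subsection{Three properties of Novikov homology}

\begin{lemma}\label{lem:three}
\begin{enumerate}
\item The set $\mathcal N$ is closed.
\item If $\omega$ is good, then $I$ is constant on a neighborhood of
$[\re\omega]$ in $U_\omega$.
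\item If $\omega$ and $e^{\ii\theta}\omega$ are good, then
$I([\re\omega])=I([\re(e^{\ii\theta}\omega)])$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is standard \cite{BR,FGS}; we recall the argument. Let $C$ be a
finite free model for the chain complex of $\wQ$. If $a\notin\mathcal N$,
then $\Lambda_a\otimes C$ has a contraction in degrees $\le q$. Truncating
it, we get $s$, defined over $\K G$, with $\partial s+s\partial=1-\psi$ in
these degrees, where the entries of $\psi$ are supported in $\{a>0\}$. For
$a'$ near $a$, they are also supported in $\{a'>0\}$. Then the
null-homotopic map $1-\psi$ is invertible over $\Lambda_{a'}$, and so
$a'\notin\mathcal N$.

For Part (2), use the pairs $(\xi,\alpha')$ from Proposition
\ref{prop:flow}(2). By Proposition \ref{prop:loc}, we have $i\in I([\alpha'])$
if and only if some $H^{-i}_c(W(\sigma),\iota_!\K[2n])$ is non-zero. This
condition involves only $\xi$.

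Part (3) follows from Theorem \ref{thm:C}.
\end{proof}

\subsection{From local to global constancy}

\begin{prop}\label{prop:global}
Let $U$ be a Hodge subspace. If $\mathcal N\cap U$ has non-empty interior
in $U$, then $U\subseteq\mathcal N$.
\end{prop}

\begin{proof}
Let $\Omega_U=\Omega\cap(U\otimes\C)$. Since $U$ is a Hodge subspace, the
map $\re\colon\Omega_U\to U$ is surjective. Hence, for each rational
subspace $U'\subsetneq U$, the complex subspace $\Omega\cap(U'\otimes\C)$ of
$\Omega_U$ is proper. Remove these countably many subspaces. What remains
is a set $\Omega^\circ$ which is dense, connected, and invariant under
multiplication by $e^{\ii\theta}$.

Let $\omega\in\Omega^\circ$. By Lemma \ref{lem:zero}, the class of $\omega$
lies in $(U_\omega\cap U)\otimes\C$, and so $U\subseteq U_\omega$.
Similarly, a residue which vanishes at $\omega$ vanishes on all of
$\Omega_U$. Therefore, if $\omega$ is good, so are all nearby forms in
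$\Omega_U$.

Every form becomes good after a suitable rotation. Define
\[
J(\omega)=I([\re(e^{\ii\theta}\omega)]),
\]
for any $\theta$ such that $e^{\ii\theta}\omega$ is good. By Lemma
\ref{lem:three}(3), this is well defined and invariant under rotations. By
Lemma \ref{lem:three}(2) and the previous paragraph, $J$ is locally
constant on $\Omega^\circ$. So it is constant there.

The real parts of the good forms in $\Omega^\circ$ are dense in $U$, and
$I$ takes the same value at all of them. One of them lies in $\mathcal N$,
by hypothesis. Hence all of them do. Since $\mathcal N$ is closed,
$U\subseteq\mathcal N$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:B}}
Let $a\in\mathcal N$. By Lemma \ref{lem:three}(2), the set $\mathcal N$
contains a neighborhood of $a$ in the Hodge subspace $U_{\omega_a}$. By
Proposition \ref{prop:global}, it contains all of $U_{\omega_a}$. Thus
$\mathcal N$ is the union of the maximal members of the family
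$\{U_{\omega_a}\}_{a\in\mathcal N}$.

Let $U$ be a maximal member, and let $b\in U$ lie in no proper rational
subspace of $U$. Then $b\in\mathcal N$ and $U\subseteq U_{\omega_b}$, so
$U=U_{\omega_b}$ by maximality. Such classes $b$ are dense in $U$. Hence
$U\in\U$, and the theorem follows from Lemma \ref{lem:finite}. \qed

\section{Applications and examples}\label{sec:app}

\subsection{Finiteness properties}
Let $G$ be a group of type $FP_q$, and let $[G,G]\subseteq N\subseteq G$. By
\cite{BR}, the group $N$ is of type $FP_q$ if and only if all non-zero
classes in $\Hom(G/N,\R)$ lie in $\Sigma^q(G,\Z)$. Theorem \ref{thm:B} turns
this into a finite linear criterion.

\begin{corollary}
Suppose $G$ has a quasi-K\"ahler classifying space. For each $q$, we have
$\Sigma^q(G,\Z)=-\Sigma^q(G,\Z)$. Moreover, there are finitely many
rational subspaces $U_l\subseteq H^1(G,\R)$ such that a subgroup
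$N\supseteq[G,G]$ is of type $FP_q$ if and only if
$\Hom(G/N,\R)\cap U_l=\{0\}$ for all $l$.
\end{corollary}

This applies to all aspherical arrangement complements, and to all
cocompact torsion-free lattices in Hermitian Lie groups.

\subsection{Betti numbers modulo $p$}
Let $M_m\to M$ be the cover with group $H_1(M,\Z/m)$. The rational Betti
numbers of $M_m$ are polynomial periodic in $m$; see \cite{SA}. For
quasi-K\"ahler manifolds, the same holds modulo $p$.

\begin{corollary}
Fix a prime $p$ and a degree $i$. There are an integer $e\ge1$ and
polynomials $P_0,\dots,P_{e-1}$ such that
$\dim H^i(M_m,\mathbb F_p)=P_r(m)$ whenever $p\nmid m$ and
$m\equiv r \pmod e$.
\end{corollary}

\begin{proof}
The dimension equals the sum, over $j\ge1$, of the number of points of
order dividing $m$ in $\V^i_j(M,\overline{\mathbb F}_p)$. By Theorem
\ref{thm:A} and inclusion--exclusion, it is enough to count such points in
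a torsion translate of a subtorus $T$. Their number is $m^{\dim T}$ if the
order of the coset modulo $T$ divides $m$, and $0$ otherwise.
\end{proof}

\subsection{The obstructions are new}
The first example passes every test based on local systems in
characteristic zero.

\begin{example}
Let $q\ge2$, and let $p$ be a prime. Start with
$(S^1\times S^1)\vee S^q$, and attach two $(q+1)$-cells along the elements
$p$ and $1+t_1+t_2$ of $\Z[t_1^{\pm1},t_2^{\pm1}]$, applied to the sphere.
Then attach a $(q+2)$-cell along the Koszul relation between them; this
class is spherical, by the Hurewicz theorem. The universal cover of the
resulting complex $Y$ is rationally acyclic. So, in characteristic zero,
$Y$ has the same twisted cohomology as $(\C^*)^2$. However,
$\V^q_1(Y,\overline{\mathbb F}_p)$ has the curve $1+t_1+t_2=0$ as a
component. By Theorem \ref{thm:A}, $Y$ is not homotopy equivalent to a
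quasi-K\"ahler manifold.
\end{example}

The second example passes every test based on finite-dimensional local
systems, over any field.

\begin{example}
By Toledo \cite{To}, there is a projective manifold $Y_0$ with an element
$s\in\pi_1(Y_0)$ of infinite order which lies in every subgroup of finite
index. Let $G=\pi_1(Y_0)\times\langle t\rangle$, and let $a\colon G\to\Z$ be
the second projection. For $q\ge2$, attach a $(q+1)$-cell to
$(Y_0\times S^1)\vee S^q$ along $w=1+(1-s)t\in\Z G$, applied to the sphere.
Call the result $Y$. By Malcev's theorem, every finite-dimensional
representation of $G$ sends $s$, and hence $w$, to the identity. So $Y$ has
the same twisted cohomology as $Y_0\times\C^*$, for all such
representations.

The Novikov homology of $Y_0\times S^1$ vanishes for both $a$ and $-a$. The
element $w$ is a unit in $\Lambda_a$, so $a\in\Sigma^q(Y,\Z)$. On the other
hand, $1-s$ is not a zero divisor. So, for $0\ne\lambda\in\Lambda_{-a}$, the
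coefficient of the highest power of $t$ in $\lambda w$ is a multiple of
$1-s$. Hence $\lambda w\ne1$, and $-a\notin\Sigma^q(Y,\Z)$. By Theorem
\ref{thm:B}, $Y$ is not homotopy equivalent to a quasi-K\"ahler manifold.
\end{example}

\end{document}
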